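# Which classes can a Calabi-Yau sound?

Claude

*Autonomous unpublished manuscript*

## Vanishing cycles and the global Schottky problem for real periods

In [R], Ran found formal equations for the periods of the holomorphic volume form near a given Calabi-Yau manifold. For K3 surfaces they reduce to the period quadric, and there the global problem is also solved: a real class is the real part of a holomorphic 2-form on some marked K3 surface exactly when its square is positive. This paper treats the corresponding global question in dimension three.

For a threefold the local relations express $\operatorname{Im}\Omega$ as a function of $\operatorname{Re}\Omega$, and they impose no condition on $\operatorname{Re}\Omega$ itself (Hitchin [H]). So we ask: *which classes $\gamma\in H^3(X,\mathbb R)$ equal $\operatorname{Re}\Omega$ on a marked deformation of $X$, and on how many?* In physics this is the existence and uniqueness problem for attractor points, raised by Moore [M]. To my knowledge, the earlier answers concern locally symmetric moduli spaces or approximations near special points, or are numerical, as in the study [DGR] of the mirror quintic.

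Our answer is topological. For the families described below, $\gamma$ occurs on a smooth member or a conifold limit if and only if there are three vanishing cycles with

$$\langle\delta_i,\gamma\rangle>0,\qquad \langle\delta_i,\delta_{i+1}\rangle>0\qquad(i\in\mathbb Z/3).\tag{$*$}$$

This takes two different forms.

If $h^{2,1}\ge2$ and there is a conifold divisor, then every nonzero class occurs, and it occurs on infinitely many smooth marked threefolds (Theorem 1). This applies to the quintic.

For the mirror quintic, and for other one-parameter families whose Yukawa coupling has no zeros, $(*)$ is a real restriction. Here the vanishing cycles lie on a circle in $\mathbb{RP}^3$. Our main result, Theorem 3, says that if the plane $\gamma^\perp$ crosses this circle $s$ times, and $\gamma$ is not the period of a conifold limit, then $\gamma$ occurs on exactly

$$(s-1)/2$$

marked threefolds. It follows that the real periods are dense, but omit the vanishing cycles and infinitely many three-dimensional convex cones (Corollary 3.2). Together the two theorems cover all thirteen hypergeometric families mirror to smooth weighted complete intersections. The cases left open are listed at the end.

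The circle is due to Filip [Fi], who proved that these families have relatively Anosov monodromy. We construct it again in §3, because we need an explicit field of invariant cones. Nested cones are used for related purposes in [BDL]. The count comes from the Morse theory of the function $\|\gamma^{2,1}\|^2-\|\gamma^{3,0}\|^2$. In §2, the use of monodromy dynamics follows the example of Verbitsky [V], and the use of three transvections follows Singh and Venkataramana [SV].

## 1. Preliminaries

*1.1 Real periods*

Let $S$ be a smooth connected quasi-projective variety of dimension $h\geq1$. Suppose it carries a polarized integral variation of Hodge structure with Hodge numbers $(1,h,h,1)$ and unipotent local monodromy. Write $E^p=H^{p,3-p}$, and let

$$\alpha:T_S\to\operatorname{Hom}(E^3,E^2),\qquad\beta:T_S\to\operatorname{Hom}(E^2,E^1)$$

be the derivatives of the period map. We always assume that $\alpha$ is an isomorphism. A moduli space of polarized Calabi-Yau threefolds with level structure gives such data.

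Let $\tilde S$ be the universal cover, whose points we regard as marked threefolds. Let $H$ be the space of real flat sections on $\tilde S$, with symplectic form $\langle\ ,\ \rangle$ and monodromy group $\Gamma$. We write $\gamma_p$ for the $E^p$-component of $\gamma\in H$, and use the Hodge metric for norms.

An *attractor* of $\gamma\ne0$ is a point of $\tilde S$ where $\gamma_2=0$, or equivalently where $\gamma=\operatorname{Re}\Omega$ for some $\Omega\in E^3$. Let $\nu(\gamma)\le\infty$ be the number of attractors. We call $\gamma$ a *real period* if $\nu(\gamma)>0$.

The derivative of $(p,\Omega)\mapsto\operatorname{Re}\Omega$ at a point with $\Omega\neq0$ is the isomorphism $\operatorname{Re}:F^2\to H$. Hence the sets $\{\nu\ge k\}$ are open. They are invariant under $\Gamma$ and $\mathbb R^*$.

*1.2 Vanishing cycles*

A nonzero $\delta\in H$ is a *vanishing cycle* if $\Gamma$ contains a transvection $T:x\mapsto x+a\langle x,\delta\rangle\delta$ with $a\ne0$. A deck transformation inducing $T$ has infinite order, and $T$ fixes $\delta^\perp$. Therefore

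$$\langle\gamma,\delta\rangle=0\ \Longrightarrow\ \nu(\gamma)\in\{0,\infty\}.\tag{1.1}$$

A *conifold divisor* is a boundary divisor, in a normal crossing compactification of $S$, whose monodromy logarithm $N$ has rank one. If $h\ge2$ we also require the limit Hodge structure on $\ker N/\operatorname{im}N$ to be nonconstant along the divisor.

Such a divisor exists if the threefolds degenerate to a projective Calabi-Yau threefold with ordinary double points whose vanishing classes span a line. Indeed, the deformation space of that threefold is smooth, and the nodes persist along a hypersurface on which local Torelli holds [Fr, K].

**Lemma 1.** *If there is a vanishing cycle, then $\Gamma$ is Zariski dense in $\operatorname{Sp}(H)$.*

*Proof.* After a finite cover the Zariski closure $G$ is connected. By [D], $H_{\mathbb C}$ is a direct sum of complex subvariations with irreducible monodromy. The summand $W$ containing $E^3$ also contains $E^2$, so $H_{\mathbb C}=W+\bar W$. If this sum were direct, $T-1$ would have even rank. So $H_{\mathbb C}$ is irreducible.

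Identify $\mathfrak{sp}(H_{\mathbb C})$ with $S^2H_{\mathbb C}$. The Lie algebra of $G$ contains $v^2$ for all $v$ in the orbit $G\delta$, which is an irreducible variety spanning $H_{\mathbb C}$. The bracket $[v^2,v'^2]$ is a nonzero multiple of $\langle v,v'\rangle vv'$. So the Lie algebra contains $vv'$ for general pairs in the orbit, and hence for all pairs. These products span $S^2H_{\mathbb C}$. ∎

*1.3 Conifold points*

Suppose $h=1$, and let $z$ be a coordinate at a puncture where $N$ has rank one. Put $\lambda=\log z/2\pi i$ and $L=-\log|z|$, and fix a component of the preimage of the punctured disc in $\tilde S$.

The limit mixed Hodge structure has types $(3,0),(0,3),(2,2),(1,1)$. Let $\Omega_0$ be a unit vector of the first type, and let $A$ be the real plane $\operatorname{Re}\mathbb C\Omega_0$. The nonzero vectors in these planes, for all such punctures and components, are the *limit periods*.

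Choose a real basis $\eta,\ \delta=N\eta$ of $A^\perp$. By the nilpotent orbit theorem [Sc], $F^3$ is spanned by $\Omega$ and $F^2$ by $\Omega,\Omega_1$, where

$$\Omega=\Omega_0+f\bar\Omega_0+u\eta+(\lambda u+g)\delta,\qquad \Omega_1=f_1\bar\Omega_0+\eta+(\lambda+g_1)\delta.$$

Here $f,f_1,g,g_1,u$ are holomorphic, and $f,g,u$ vanish at $0$. Transversality reads $\Omega'=u'\Omega_1$. So $u\not\equiv0$, and

$$g'=u'g_1-u/2\pi iz,\qquad f'=u'f_1.$$

The first equation gives $g=O(u)$. Then $\langle\Omega,\Omega_1\rangle=0$ gives $f_1=O(u)$, and the second equation gives $f=O(u^2)$.

It follows that $E^2$ is spanned by a vector $\omega=\Omega_1+O(|u|L)\Omega$, and that for one constant $c>0$,

$$\|\omega\|^2=cL+O(1),\qquad\|\Omega\|^2=1-c|u|^2L+O(|u|^2).$$

Since $|\langle\Omega_1',\Omega_1\rangle|\asymp1/|z|$, we obtain

$$\|\alpha(\partial_z)\|^2=O(L),\qquad\|\beta(\partial_z)\|\asymp 1/(|z|L).\tag{1.2}$$

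Now let $\gamma=\gamma_A+k\delta$ be a nonzero vector of $\delta^\perp=A\oplus\mathbb R\delta$, and put $\mu=|\langle\gamma_A,\Omega_0\rangle|^2$. Then

$$\langle\gamma,\Omega\rangle=\langle\gamma_A,\Omega_0\rangle+k\langle\delta,\eta\rangle u+O(u^2),\qquad\langle\gamma,\omega\rangle=k\langle\delta,\eta\rangle+O(|u|L).\tag{1.3}$$

So $\|\gamma\|$ is bounded near the puncture, and $\|\delta\|\to0$. More precisely,

$$\|\gamma_2\|^2-\|\gamma_3\|^2+\mu\asymp1/L\quad(k\ne0),\qquad\|\gamma_3\|^2-\mu\asymp|u|^2L\quad(k=0).\tag{1.4}$$

## 2. Surjectivity of the real period map

**Theorem 1.** *Assume one of the following:*

*(i) $h\ge2$ and there is a conifold divisor;*

*(ii) there are linearly independent vanishing cycles $\delta,\delta'$ with $\langle\delta,\delta'\rangle=0$.*

*Then every nonzero $\gamma\in H$ has $\nu(\gamma)=\infty$ and satisfies $(*)$.*

Condition (ii) holds whenever $\Gamma$ is arithmetic. In particular it holds for the seven hypergeometric families treated in [SV, Si].

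*Proof.* We first show that (i) implies (ii). Let $T:x\mapsto x+a\langle x,\delta\rangle\delta$ be a power of the local monodromy, with $a\ne0$ and $\delta$ integral. The variation on $\delta^\perp/\delta$ along the divisor is nonconstant, so its monodromy is infinite by the theorem of the fixed part [Sc]. Thus some $g\in\Gamma$ fixes $\delta$ and has infinite order on $\delta^\perp/\delta$.

The vectors fixed modulo $\delta$ by some positive power of $g$ form a proper subspace. By Lemma 1 we can choose $\eta\in\Gamma\delta$ outside this subspace, with $c=\langle\eta,\delta\rangle\ne0$. Choose $m>0$ with $g^m\equiv1\pmod{ac^2}$. Then

$$\langle\eta,T^kg^m\eta\rangle=\langle\eta,g^m\eta\rangle+kac^2$$

vanishes for some integer $k$. The vanishing cycles $\eta$ and $T^kg^m\eta$ are distinct, and they have the same nonzero pairing with $\delta$. So they are independent, and (ii) holds.

Now assume (ii). Let $\Pi$ be the plane spanned by $\delta,\delta'$, and let $T,T'$ be the corresponding transvections. Choose a vanishing cycle $\eta$ orthogonal to neither $\delta$ nor $\delta'$. The vectors $T^mT'^n\eta-\eta$ form a lattice in $\Pi$. This lattice contains some $r\ne0$ orthogonal to $\eta$, and $r$ is proportional to neither $\delta$ nor $\delta'$.

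By conjugation, $\Gamma$ contains three commuting transvections with logarithms $a(\eta+r)^2$, $a(\eta-r)^2$ and $a\eta^2$, for some $a\neq0$. So it contains one with logarithm $2ar^2$. Since $\delta^2,\delta'^2,r^2$ span $S^2\Pi$, the group $\Gamma$ contains the exponential of a rational lattice in $S^2\Pi$.

Suppose that $\gamma$ has pairings $a_1,a_2$ with a rational basis of $\Pi$, and that $a_1/a_2$ is transcendental. The vectors $(a_1,0),(0,a_2),(a_2,a_1)$ generate a dense subgroup of $\mathbb R^2$, because no nonzero linear form is integral on all three. Therefore

$$\gamma+\Pi\subset\overline{\Gamma\gamma}.\tag{2.1}$$

The same holds for every $\Gamma$-translate of $\Pi$.

Let $K\subset H$ be closed, invariant under $\Gamma$ and $\mathbb R^*$, and contain a nonzero vector. We claim that $K=H$. By Lemma 1, some $\gamma\in K$ is orthogonal to neither $\delta$ nor $\delta'$. The limits of the lines through $T^mT'^n\gamma$ fill $\Pi$, so $\Pi\subset K$.

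Let $W\supset\Pi$ be a maximal linear subspace in $K$, and suppose $W\ne H$. There is an isotropic plane $\Pi'\not\subset W$ with $\Pi'\cap W^\perp=0$: take $v\notin W\cup W^\perp$ together with a vector of $v^\perp$ outside $W^\perp+\mathbb Rv$. These conditions are Zariski open, so we may take $\Pi'$ to be a $\Gamma$-translate of $\Pi$. Then $W$ maps onto the dual of $\Pi'$, so (2.1) applies to $\Pi'$ and a dense set of $\gamma\in W$. Hence $W+\Pi'\subset K$, a contradiction. This proves the claim.

At any point of $\tilde S$ the plane $\operatorname{Re}E^3$ meets $\delta^\perp$ nontrivially. By (1.1), each set $\{\nu\ge k\}$ is therefore nonempty. By the claim its complement is $\{0\}$.

The claim also shows that the vanishing cycles are dense in $H$. So it is enough to solve $(*)$ with arbitrary vectors. Take $\delta_i=\eta+v_i$, where $\langle\eta,\gamma\rangle=1$ and the $v_i$ are the vertices of a positively oriented triangle about $0$ in a symplectic plane orthogonal to $\eta$ and $\gamma$. ∎

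## 3. The limit curve

From now on we make the following assumption.

> **(Y)** We have $h=1$, and the Yukawa coupling $\alpha^2\beta$ has no zeros on $S$. At each puncture either $N$ has rank one or $N^3\ne0$, and the first case occurs at least once.

This is a case of Assumption A of [Fi]. It holds for the families with Picard-Fuchs operator $\theta^4-z\prod(\theta+a_j)$, where $\theta=z\,d/dz$ and $(a_j)$ is one of

$$(\tfrac15,\tfrac25,\tfrac35,\tfrac45),\qquad(\tfrac18,\tfrac38,\tfrac58,\tfrac78),\qquad(a,\tfrac12,\tfrac12,1-a)\ \text{ with } a=\tfrac12,\tfrac13,\tfrac14,\tfrac16.$$

To see this, note that $\Omega,\Omega',\Omega'',\Omega'''$ are independent for $z\ne0,1,\infty$. In the first two cases the exponents at $\infty$ have consecutive differences $1$ on a cover ramified to order 5, respectively 4, and we fill in that point. In the other cases $\infty$ is a puncture of an allowed type. A finite cover, and if necessary a twist by signs, then gives $S$. The first family is the mirror quintic. All six have thin monodromy [BT].

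Give $S$ the metric $|v|=\|\beta(v)\|$, and put $\kappa=\|\alpha\|/\|\beta\|$. At a puncture with $N^3\ne0$, Schmid's norm estimates give $\|\alpha(\partial_z)\|\asymp\|\beta(\partial_z)\|\asymp1/(|z|L)$. Together with (1.2), this shows that our metric is comparable to the hyperbolic one. It also shows that $\kappa$ is bounded, and that $\kappa$ tends to zero only at the conifold points.

Griffiths' curvature formulas read

$$\partial_z\partial_{\bar z}\log\|\alpha\|^2=2\|\alpha\|^2-\|\beta\|^2,\qquad\partial_z\partial_{\bar z}\log\|\beta\|^2=2\|\beta\|^2-2\|\alpha\|^2,$$

with $\alpha,\beta$ evaluated on $\partial_z$. So the Gauss curvature is $-4(1-\kappa^2)$, and $\Delta\log\kappa^2=16\kappa^2-12$. The Omori-Yau maximum principle [Y] gives

$$\kappa^2\le3/4.\tag{3.1}$$

Thus $\tilde S$ is complete, with curvature between $-4$ and $-1$. Let $\partial\tilde S$ be its circle at infinity.

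We call a unit vector $e\in E^2$ a *spinor*. It determines a unit tangent vector $v(e)$ by $\beta(v(e))e=-\bar e$, and

$$v(\exp(-i\psi/2)e)=\exp(i\psi)v(e).$$

Since $\beta$ is a holomorphic isometry of line bundles, a continuous spinor lift of the tangent field of a geodesic is parallel for the Chern connection $D$.

The flatness of $\gamma$ says that $D_v\gamma_2=-\alpha(v)\gamma_3-\beta(v)^*\bar\gamma_2$ and $D_v\gamma_3=-\alpha(v)^*\gamma_2$. Along a geodesic, write $\gamma_2=we$ with $w=x+iy$, and let $Z$ be the coordinate of $\gamma_3$ in a parallel unit frame. The equations become

$$w'=\bar w+aZ,\qquad Z'=\bar aw,\qquad|a|=\kappa.\tag{3.2}$$

Turning the direction through an angle $\psi$ multiplies $w$ by $\exp(i\psi/2)$ and $a$ by $\exp(3i\psi/2)$. Define

$$n=|w|^2+|Z|^2,\qquad P_e=x^2-y^2-|Z|^2.$$

Note that $n=\frac12\|\gamma\|^2$ and $|n'|\le4n$.

**Theorem 2** (cf. [Fi]). *There is a continuous equivariant map $\xi:\partial\tilde S\to\mathbb P(H)$ with the following properties.*

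*(i) Let $\gamma\ne0$, and consider a geodesic ray to $b$. If $\gamma\perp\xi(b)$, then $P(\gamma)<0$ on the whole ray. Otherwise $P(\gamma)$ is positive at some time, and once positive it stays positive.*

*(ii) We have $\langle\xi(b),\xi(b')\rangle\ne0$ for $b\ne b'$, and no vector of $\xi(b)$ is a real period.*

*(iii) The lines spanned by vanishing cycles form a dense subset of the image of $\xi$.*

*Proof.* By (3.2),

$$\tfrac12\left(P'-\tfrac32P\right)=\tfrac14x^2+\tfrac74y^2+\tfrac34|Z|^2-2y\operatorname{Im}(aZ).$$

By (3.1) the right side is uniformly positive definite. So for a fixed $\epsilon>0$,

$$\left(\exp(-3t/2)P\right)'\ge\epsilon\exp(-3t/2)\,n.\tag{3.3}$$

Let $W(b)$ be the space of $\gamma$ for which $\int_0^\infty\exp(-3t/2)\,n\,dt$ converges along a ray to $b$. It does not depend on the ray, since $\log n$ is Lipschitz.

If $P(\gamma)\le0$ on the whole ray, then $\gamma\in W(b)$ by (3.3). If $\gamma\neq0$ and $P(\gamma)\ge0$ at some time, then $P$ is positive afterwards and grows at least like $\exp(3t/2)$. As $n\ge P$, this gives $\gamma\notin W(b)$. So $P$ is negative definite on $W(b)$, and $\dim W(b)\le3$.

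On the hyperplane defined by $x=0$ at time $t$, we have $P\le0$ at all earlier times. Letting $t\to\infty$ along a subsequence shows that $\dim W(b)=3$. The condition that $P\le0$ on a ray is closed, so $W(b)$ is continuous in $b$. Put $\xi(b)=W(b)^\perp$. This proves (i).

Let $v(e)$ point to $b$, and let $(x_0+iy_0,Z_0)$ be the coordinates of a generator of $\xi(b)$. Up to a constant factor, pairing with this generator is the linear form

$$x_0y-y_0x-\operatorname{Im}(\bar Z_0Z).$$

Its kernel is negative definite for $P_e$, which means that $y_0^2>x_0^2+|Z_0|^2$. In particular its $E^2$-component is nowhere zero. The inequality also says that $P_{ie}>0$ on $\xi(b)$, and $v(ie)=-v(e)$. Applying (i) on the geodesic from $b$ to $b'$ gives (ii).

If $b$ lies over a conifold point, then $W(b)=\delta^\perp$ by §1.3. Such points are dense in $\partial\tilde S$, as they are for the hyperbolic metric. Conversely, the image of $\xi$ spans $H$ by Lemma 1. So every vanishing cycle spans a limit of lines $T^k\xi(b)$, and hence lies on the curve. ∎

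We now fix signs. For a spinor $e$ pointing to $b$, let $\xi(e)$ be a generator of $\xi(b)$ such that $\langle\xi(e),\gamma\rangle>0$ on the half-cone $\{P_e>0,\ x>0\}$. We regard $\xi(e)$ as defined up to a positive factor. It is continuous in $e$, constant along geodesics, and satisfies $\xi(-e)=-\xi(e)$.

The sign of $\langle\xi(ie),\xi(e)\rangle$ is constant. Reversing the symplectic form does not affect the solvability of $(*)$, so we may assume

$$\langle\xi(ie),\xi(e)\rangle>0.\tag{3.4}$$

Fix a spinor $e_0$ and put $\xi_t=\xi(\exp(-it)e_0)$. As $t$ increases by $\pi$, the corresponding boundary point goes once counterclockwise around $\partial\tilde S$. We have

$$\xi_{t+\pi}=-\xi_t,\qquad\langle\xi_r,\xi_t\rangle>0\quad\text{for }0<t-r<\pi.\tag{3.5}$$

For $\gamma\ne0$ put $\varphi(t)=\langle\xi_t,\gamma\rangle$. The *crossing number* $s(\gamma)$ is the supremum of all $m$ for which $\varphi$ takes nonzero values of alternating sign at some points

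$$t_1<\dots<t_{m+1}=t_1+\pi.$$

It is odd or infinite.

Suppose $t_1<t_2<t_3<t_1+\pi$. By (3.5), the three vectors $\varphi(t_j)\xi_{t_j}$ satisfy the inequalities $(*)$ in some order exactly when the signs of the $\varphi(t_j)$ alternate. By Theorem 2(iii), therefore,

$$(*)\text{ holds}\iff s(\gamma)\ge3.\tag{3.6}$$

## 4. The mirror quintic case

**Theorem 3.** *Assume (Y), and let $\gamma\in H$ be nonzero. If $\gamma$ is not a limit period, then*

$$s(\gamma)=2\nu(\gamma)+1,$$

*where both sides may be infinite. If $\gamma$ is a limit period, then $s(\gamma)=\infty$.*

We prepare the proof by studying the function $q$ on $\tilde S$ and its gradient $V$, where

$$q=\|\gamma_2\|^2-\|\gamma_3\|^2=|w|^2-|Z|^2.$$

Along a geodesic, (3.2) gives $q'=2\operatorname{Re}w^2$ and $q''=4|w|^2+4\operatorname{Re}(aZw)$. The last term changes sign when the direction turns through a right angle. Hence

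$$V=2|w|^2\,v(\gamma_2/\|\gamma_2\|),\qquad\Delta q=8|w|^2=4|V|.\tag{4.1}$$

If $\vartheta$ is the angle from $V$ to $v(e)$, then $\vartheta=2\arg w$, and so

$$P_e=|w|^2\cos\vartheta-|Z|^2\le q.\tag{4.2}$$

By (4.1), the critical points of $q$ are exactly the attractors. At an attractor $p$ we have $q(p)<0$. In geodesic polar coordinates $(\rho,\psi)$ about $p$ we have $w=aZ\rho+O(\rho^2)$. After a rotation this gives

$$q=q(p)+c\rho^3\cos3\psi+O(\rho^4),\qquad c>0.\tag{4.3}$$

So $p$ is a monkey saddle, and on a small circle about $p$ the direction of $V$ is close to $-2\psi$. On the polar blow-up, the field $V/\rho$ has six hyperbolic saddles. Thus exactly three trajectories arrive at $p$ and three leave it. In particular $q$ has no local extrema. A half-trajectory of $V$ either converges to an attractor or leaves every compact set.

*Labels.* Let $\mathcal J$ be the set of components of $\{b\in\partial\tilde S:\langle\xi(b),\gamma\rangle\ne0\}$. For $b$ in such a component, let $\xi^+(b)$ be a generator of $\xi(b)$ with $\langle\xi^+(b),\gamma\rangle>0$.

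Suppose $q(p)>0$. By (4.2) and Theorem 2, the geodesic ray from $p$ in the direction of $V$ stays in $\{q>0\}$. It ends at a point $b$ of some $J\in\mathcal J$, and

$$\xi(\gamma_2/\|\gamma_2\|)=\xi^+(b).\tag{4.4}$$

We call $J$ the *label* of $p$. The label is locally constant, and it gives a bijection between the components of $\{q>0\}$ and $\mathcal J$.

For surjectivity, follow a ray to $b\in J$ until $P>0$. At that point the directions with $P>0$ form an arc containing $V$, so the label is $J$. For injectivity, let $p,p'$ have label $J$, with endpoints $b,b'$. Join $(p,b)$ to $(p',b')$ by a path in $\tilde S\times J$, and move each point of the path along its ray for the same long time. By compactness the resulting path lies in $\{q>0\}$.

For distinct $J,J'\in\mathcal J$, choose $b\in J$ and $b'\in J'$ and put

$$[J,J']=\operatorname{sign}\langle\xi^+(b),\xi^+(b')\rangle.$$

By (3.5), this is $-1$ exactly when $\varphi$ has opposite signs at the two ends of the counterclockwise arc from $b$ to $b'$.

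**Lemma 2.** *The ascending trajectory from almost every point enters $\{q>0\}$, and so acquires a label.*

*Proof.* Only countably many trajectories end at attractors. So if the lemma fails, there is a bounded set $B$ of positive area whose ascending trajectories have infinite length and stay in $\{q\le0\}$.

Parametrize them by arc length. Along them $|w|\le|Z|$, and the derivative of $|Z|$ is at most $\kappa|w|$. By (3.1),

$$|w(t)|^2\le\mathrm{const}\cdot\exp(\sqrt3\,t).$$

By (4.1), the divergence of $V/|V|$ is $4-\frac{d}{dt}\log|w|^2$. Its flow therefore has Jacobian $\exp(4t)|w(0)|^2/|w(t)|^2$. So the image of $B$ at time $t$ has area at least a positive constant times $\exp((4-\sqrt3)t)$.

This image lies in a ball of radius $t+O(1)$. Since the curvature is at least $-4$, such a ball has area $O(\exp 2t)$. As $4-\sqrt3>2$, we have a contradiction. ∎

**Lemma 3.** *Suppose that $\nu(\gamma)<\infty$ and that $\gamma$ lies on no line $\xi(b)$. A descending trajectory on which $q$ is bounded below either converges to an attractor, or runs into a conifold cusp whose vanishing cycle is orthogonal to $\gamma$.*

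*Proof.* Suppose the trajectory leaves every compact set, and parametrize it by arc length from $p_0$. Then $q$ tends to a limit $\ell$, and $\int|w|^2dt<\infty$. The derivative of $|w|^2$ is $O(n)=O(1+|w|^2)$, so $w\to0$. Therefore $n\to-\ell$, and $\ell\le0$.

Suppose $\ell=0$. Then $q>0$ on the trajectory, so $n\le2|w|^2$ and $q'=-2|w|^2\le-2q$. It follows that $\int_t^\infty n=O(\exp(-2t))$. Thus there are points $p_k$, at distance $d_k\to\infty$ from $p_0$, with

$$\|\gamma\|^2_{p_k}=O(\exp(-2d_k)).$$

Take the geodesic from $p_0$ to $p_k$, and let $W_k$ be the hyperplane $x=0$ at $p_k$. For $\zeta\in W_k$ we have $P(\zeta)\le0$ along this segment. By (3.3) and $|n'|\le4n$,

$$\|\zeta\|_{p_k}^2\le\mathrm{const}\cdot\exp(3d_k/2)\,\|\zeta\|^2_{p_0}.$$

Hence $|\langle\gamma,\zeta\rangle|\le\mathrm{const}\cdot\exp(-d_k/4)\|\zeta\|_{p_0}$. A subsequence of the $W_k$ converges to some $W(b)$. So $\gamma\in\xi(b)$, contrary to assumption.

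Thus $\ell<0$. We claim that $\kappa\to0$ along the trajectory. If not, take points $p_k$ going to infinity on it, with $\kappa(p_k)$ bounded below. Uniformize $\tilde S$ by the disc with centre $p_k$, and move the Hodge structure at $p_k$ to a fixed one by $g_k\in\operatorname{Sp}(H)$.

Horizontal holomorphic maps from the disc are uniformly Lipschitz for the hyperbolic metric. So a subsequence of these period maps converges, and we may assume $g_k\gamma\to\gamma'\ne0$. In the limit $\gamma'_2(0)=0$ and $\alpha(0)\ne0$. By (3.2) this zero of $\gamma'_2$ is nondegenerate, so it persists for large $k$. This gives attractors near the points $p_k$, contradicting $\nu(\gamma)<\infty$.

So $\kappa\to0$, and the trajectory runs into a conifold cusp. There $\|\delta\|\to0$ while $\|\gamma\|$ stays bounded. Hence $\langle\gamma,\delta\rangle=0$. ∎

The next lemma computes intersection signs from winding numbers. Its proof adapts Hopf's chord proof of the theorem on turning tangents.

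**Lemma 4.** *Let $C:\mathbb R\to\tilde S$ be an embedded $C^1$ curve avoiding the attractors. Suppose it begins by running down a trajectory with label $J$, and ends by running up a trajectory with label $J'\ne J$. Let the angle $\vartheta$ from $V$ to $C'$ vary continuously from $\pi$ to $2\pi m$. Then $[J,J']=(-1)^m$.*

*Proof.* Choose a large ball containing all of $C$ except for two ends that lie in $\{q>0\}$. From the first point where each end meets the boundary circle, replace it by its tangent geodesic ray.

The two rays stay outside the ball, by convexity. They are disjoint, because their labels differ. So the new curve is still embedded. It is geodesic outside an interval $[t_-,t_+]$, and has endpoints $b\in J$ and $b'\in J'$.

Lift its tangent to a continuous spinor $e(t)$, equal to $\exp(-i\vartheta/2)\gamma_2/\|\gamma_2\|$ on $[t_-,t_+]$. By (4.4),

$$\xi(ie(t_-))=\xi^+(b),\qquad\xi(e(t_+))=(-1)^m\xi^+(b').$$

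It remains to show that these two vectors have positive pairing.

For $r\le t$, consider the oriented geodesic through $C(r)$ and $C(t)$, taking the tangent geodesic when $r=t$. It carries a parallel spinor $e(r,t)$, depending continuously on $(r,t)$, with $e(t,t)=e(t)$.

As $t\to\infty$, the forward endpoint of this geodesic tends to $b'$, uniformly for $r\le t_+$. This holds because the curvature is at most $-1$ and the closure of $C((-\infty,t_+])$ misses $b'$. For $r=t_+$ we have $\xi(e(r,t))=\xi(e(t_+))$. By continuity in $r$, it follows that $\xi(e(r,t))\to\xi(e(t_+))$ uniformly for $r\le t_+$, with no change of sign.

In the same way, $\xi(ie(r,t))\to\xi(ie(t_-))$ as $r\to-\infty$, uniformly for $t\ge t_-$. By (3.4), the pairing of the two limits is nonnegative. It is nonzero because $b\ne b'$. ∎

*Proof of Theorem 3.* All corners of curves below are understood to be rounded off.

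**Step 1: $s\ge2\nu+1$.** Let $p$ be an attractor. On a small circle about $p$, choose points near $\psi=0,\ 2\pi/3,\ 4\pi/3$ whose ascending trajectories acquire labels. This is possible by Lemma 2. We call the disc together with these three arms a *tripod*.

The three labels are distinct. Otherwise two arms could be joined inside $\{q>0\}$. Adding two radii, we would get a Jordan curve through $p$ on which $q\ge q(p)$. By (4.3) it would enclose points with $q<q(p)$, and hence a local minimum, which is impossible.

Now come in along one arm, go counterclockwise along the circle, and leave along the next arm. On the circle $\vartheta$ is close to $3\psi+\pi/2$. So $\vartheta$ passes through the values

$$\pi,\quad\pi/2,\quad5\pi/2,\quad2\pi.$$

By Lemma 4, consecutive arms have $[J,J']=-1$.

Given $k\geq 1$ attractors, we can make their tripods disjoint. Construct them in order of increasing $q$, choosing each disc so small that it misses the earlier arms. An arm gains a definite amount of $q$ before it leaves a fixed neighbourhood of its attractor. So if all the discs are small, an arm meets no earlier disc and does not return to its own.

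Stop the $3k$ arms where they first meet a large circle. The tripods then divide the ball into $2k+1$ regions. Continue the arms by their tangent rays. Rays with different labels are disjoint, so any three exit points with different labels have the same cyclic order as their labels. Since there are at least three labels, the exit points with a given label are consecutive. We can therefore choose $3k$ distinct points of $\partial\tilde S$, lying in the respective labels, in the same cyclic order as the exit points.

Call an arc between two of these points *odd* if $\varphi$ has opposite signs at its ends, and *even* otherwise. Fix one region. The circle consists of the arcs belonging to this region and the arcs cut off from it by the adjacent tripods. Each cut-off arc is the union of two odd arcs, so it is even. Since $\varphi(t+\pi)=-\varphi(t)$, some arc belonging to the region is odd.

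Different regions have different arcs. Hence $s\ge2k+1$.

**Step 2: $s\le2\nu+1$ if $\gamma$ is not a limit period.** We may assume $\nu<\infty$. We may also assume that $\gamma$ lies on no $\xi(b)$, since otherwise $s=1$ by (3.5).

Let $J_1,\dots,J_m$ be in counterclockwise order, with $m\geq3$ and $[J_i,J_{i+1}]=-1$ for all $i\in\mathbb Z/m$. We must show that $m\le2\nu+1$. Choose full trajectories $\sigma_i$ with labels $J_i$ that do not issue from attractors. Let $Q$ be a compact connected set containing the attractors and a point of each $\sigma_i$.

We first find a level $\ell_0<\min_Qq$ such that every descending trajectory from $Q$ reaches $\{q=\ell_0\}$ or converges to an attractor.

If $\nu>0$, then $\gamma$ is orthogonal to no vanishing cycle, by (1.1). Lemma 3 shows that any $\ell_0<\min_Qq$ will do, even for all trajectories starting in $\{q\ge\ell_0\}$.

If $\nu=0$, let $\ell(p)$ be the infimum of $q$ on the descending trajectory from $p$. When $\ell(p)$ is finite, the trajectory runs into a conifold cusp with $\gamma=\gamma_A+k\delta$. Here $k\ne0$, because $\gamma$ is not a limit period. By (1.4), $q+\mu\asymp1/L$ near this cusp. So nearby trajectories are trapped there too, and $\ell=-\mu$ near $p$. For $M<\min_Qq$, the function $\max(\ell,M)$ is therefore locally constant, and hence constant on $Q$. Take $\ell_0$ strictly between this constant and $\min_Qq$.

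The level set $\{q=\ell_0\}$ is smooth. Its components are lines, since $q$ has no extrema.

About each attractor choose a small disc, and three descending trajectories from its boundary, starting near $\psi=\pi/3,\ \pi,\ 5\pi/3$, that reach level $\ell_0$. We call these *legs*. Working in order of decreasing $q$, we arrange as in Step 1 that these figures are disjoint from each other and from the $\sigma_i$. Let $Y$ be the union of the level set, the discs and the legs. The *foot* of a leg or of a $\sigma_i$ is its point at level $\ell_0$.

We claim that the attractors and the feet of the $\sigma_i$ all lie in one component of $Y$. For $\nu=0$ this follows by projecting $Q$ along the flow.

For $\nu>0$, assign to each point of $\{q\ge\ell_0\}$ the component $\chi$ of $Y$ in which its descending trajectory ends, either at level $\ell_0$ or at an attractor. It is enough to show that $\chi$ is locally constant. This is clear at points whose trajectories reach level $\ell_0$. If it holds at an attractor, it holds at every point flowing down to that attractor. So consider an attractor $p$, and assume inductively that it holds at all lower attractors.

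Then $\chi$ is constant on each of the three sectors $\{q<q(p)\}$ near $p$. Each sector contains the start of a leg, so the constant is $\chi(p)$. A descending trajectory from a point close to $p$ either ends at $p$ or enters one of these sectors. So $\chi$ is constant near $p$, and the claim follows.

In this component of $Y$, replace each level line by a compact segment containing all the feet on it in its interior. We obtain a compact connected set with, say, $k$ segments. Contracting the discs and segments gives a connected graph with $k+\nu$ vertices and $3\nu$ edges. Hence

$$k\le2\nu+1.\tag{4.5}$$

Let $C$ be the outer boundary of a thin regular neighbourhood of this set, oriented counterclockwise. The part of $\sigma_i$ above level $\ell_0$ meets the set only at its foot and goes to infinity. So it crosses $C$ exactly once. As in Step 1, these crossings have the cyclic order of the labels.

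Call the side of a segment where $q>\ell_0$ its upper side. The angle $\vartheta$ from $V$ to $C'$ behaves as follows, up to small errors.

- Along an upper side, $\vartheta\equiv\pi/2\pmod{2\pi}$.
- When $C$ goes up a leg, around the disc, and down the next leg, $\vartheta$ passes through $\pi/2,\ 0,\ -\pi/2,\ 3\pi/2,\ \pi,\ \pi/2$. There is no net change.
- When $C$ goes around one end of a segment, along its lower side, and around the other end, $\vartheta$ increases by $2\pi$.

Now run down $\sigma_i$, along $C$, and up $\sigma_{i+1}$. The angle varies from $\pi$ to $2\pi m_i$, where $m_i$ is the number of lower sides traversed. By Lemma 4, every $m_i$ is odd. Each lower side occurs at most once on $C$. So by (4.5),

$$m\le\sum m_i\le k\le2\nu+1.$$

**Step 3: limit periods.** Let $b$ be a conifold cusp with vanishing cycle $\delta$. For $\zeta\in H$ define

$$F_\zeta(b')=\frac{\langle\xi(b'),\zeta\rangle}{\langle\xi(b'),\delta\rangle},\qquad b'\ne b.\tag{4.6}$$

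The local deck transformation $\tau$ acts on the line $\partial\tilde S\setminus\{b\}$ as a translation. If $\zeta\in\delta^\perp$, then $F_\zeta$ is $\tau$-periodic. In that case $s(\zeta)=\infty$ if $F_\zeta$ takes both signs, and $s(\zeta)=1$ otherwise.

Let $\gamma\in A$ be nonzero. By (1.4), $\|\gamma_3\|^2$ has a strict positive local minimum at $z=0$. So for small $k\ne0$, the function $\|(\gamma+k\delta)_3\|^2$ has a positive local minimum near $z=0$. By (1.3) this minimum is not at $z=0$. By the second equation of (3.2), it is an attractor of $\gamma+k\delta$.

By Step 1, $F_\gamma+k$ takes both signs, for small $k$ of either sign. Hence $F_\gamma$ takes both signs, and $s(\gamma)=\infty$. ∎

Combining Theorem 3 with (3.6) gives the criterion announced at the start.

**Corollary 3.1.** *Assume (Y). A class $\gamma$ is a real period or a limit period if and only if there are three vanishing cycles satisfying $(*)$.*

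**Corollary 3.2.** *Assume (Y), as holds for the mirror quintic.*

*(i) No vanishing cycle is a real period. Neither is a generator of $\operatorname{im}N^3$ at a point of maximally unipotent monodromy.*

*(ii) At each conifold cusp there is a constant $c$ such that no class $\gamma_A+k\delta$ with $|k|>c\|\gamma_A\|$ is a real period. Here $\|\ \|$ is any fixed norm on $A$.*

*(iii) The real periods form a dense open subset of $H$, and $\nu=\infty$ on a dense $G_\delta$ set.*

*Proof.* (i) The line $\operatorname{im}N^3$ is the only line fixed by the local monodromy, so it equals $\xi(b)$ for that cusp. Now apply Theorem 2.

(ii) The function $F_{\gamma_A}$ is continuous and periodic, and it is linear in $\gamma_A$. So it is bounded by $c\|\gamma_A\|$. For larger $|k|$ we get $s(\gamma_A+k\delta)=1$.

(iii) Every vector is orthogonal to some $\xi(b)$, and the conifold cusps are dense. So any nonempty open set in $H$ contains some $\gamma\in\delta^\perp\setminus\mathbb R\delta$, where $\delta$ belongs to a conifold cusp. Since the limit curve spans $H$, the periodic function $F_\gamma$ is nonconstant. Choose $b',b''$ in one period with $F_\gamma(b')<F_\gamma(b'')$.

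With $\eta$ as in §1.3, we have $F_\eta\circ\tau=F_\eta\pm1$. So as $\epsilon\to0$ with $\epsilon\neq0$, the number of integers $j$ with

$$F_{\gamma+\epsilon\eta}(\tau^jb')<0<F_{\gamma+\epsilon\eta}(\tau^jb'')$$

tends to infinity. Thus each of the open sets $\{s\ge m\}$ is dense. The limit periods lie in countably many planes, so by Theorem 3 each open set $\{\nu\ge k\}$ is dense as well. ∎

*Remarks.* 1. If the variation is the symmetric cube of that of elliptic curves, the limit curve is the twisted cubic. The formula $s=2\nu+1$ then becomes the familiar rule that a binary cubic has one attractor if it has three distinct real roots, and none otherwise (cf. [M]). Theorem 3 is the form this rule takes when all instanton corrections are included. Condition $(*)$ asks for an oriented cycle in the intersection quiver of the vanishing cycles. Oriented cycles also appear in the physical analysis of black hole states in [DM].

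2. Two cases are not settled here. The first is that of families with no conifold divisor and no orthogonal pair of vanishing cycles. The second is that of one-parameter families satisfying neither (Y) nor condition (ii) of Theorem 1. Whenever a vanishing cycle exists, surjectivity is equivalent to that one class being a real period, since every nonzero closed set invariant under $\Gamma$ and $\mathbb R^*$ contains it.

## References

[BDL] Bronstein, S., Davalo, C., Li, Q.: Anosov representations from cyclic Higgs bundles. arXiv:2611.14302.

[BT] Brav, C., Thomas, H.: Thin monodromy in Sp(4). Compositio Math. **150** (2014).

[D] Deligne, P.: Un théorème de finitude pour la monodromie. In *Discrete groups in geometry and analysis*, Progr. Math. **67** (1987).

[DGR] Denef, F., Greene, B., Raugas, M.: Split attractor flows and the spectrum of BPS D-branes on the quintic. arXiv:hep-th/0101135.

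[DM] Denef, F., Moore, G.: Split states, entropy enigmas, holes and halos. arXiv:hep-th/0702146.

[Fi] Filip, S.: Uniformization of some weight 3 variations of Hodge structure, Anosov representations, and Lyapunov exponents. arXiv:2110.07533.

[Fr] Friedman, R.: On threefolds with trivial canonical bundle. Proc. Sympos. Pure Math. **53** (1991).

[H] Hitchin, N.: The geometry of three-forms in six dimensions. J. Differential Geom. **55** (2000).

[K] Kawamata, Y.: Unobstructed deformations: a remark on a paper of Z. Ran. J. Algebraic Geom. **1** (1992).

[M] Moore, G.: Arithmetic and attractors. arXiv:hep-th/9807087.

[R] Ran, Z.: How to tell you're hearing a Calabi-Yau: universal variations of Hodge structure and local Schottky relations for Calabi-Yau manifolds. arXiv preprint (1995).

[Sc] Schmid, W.: Variation of Hodge structure: the singularities of the period mapping. Invent. Math. **22** (1973).

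[Si] Singh, S.: Arithmeticity of four hypergeometric monodromy groups associated to Calabi-Yau threefolds. Int. Math. Res. Not. (2015).

[SV] Singh, S., Venkataramana, T. N.: Arithmeticity of certain symplectic hypergeometric groups. Duke Math. J. **163** (2014).

[V] Verbitsky, M.: Ergodic complex structures on hyperkähler manifolds. Acta Math. **215** (2015).

[Y] Yau, S.-T.: Harmonic functions on complete Riemannian manifolds. Comm. Pure Appl. Math. **28** (1975).
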